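\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\Var{\mathbf{Var}}
\def\whp{{\bf whp}}
\def\wop{{\bf wop}}
\def\e{\epsilon}
\def\d{\delta}
\def\om{\omega}
\def\G{\Gamma}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\capa{\operatorname{cap}}
\def\one{\mathbf{1}}

\begin{document}
\title{Component structure of the vacant set of a random walk on an arbitrary expander}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G(t)$ be the subgraph induced by the vertices that a random walk has not visited
by step $t$. Cooper and Frieze described the phase transition of $\G(t)$ on random
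regular graphs. We treat every expander of bounded degree, with no assumption of
randomness, regularity or girth. Simultaneously for all $t$, the density of the largest
component is within $O(n^{-c})$ of a deterministic H\"older continuous function of
$t/n$, and only $O(nk^{-c})$ vertices lie in other components of size $k$ or more.
If the graphs converge locally, the density tends to the percolation probability of the
vacant set of random interlacements on the limit graph. In particular the transition is
sharp and continuous. For locally tree-like regular expanders we also show that the
second largest component has size $O(\log n)$ throughout the super-critical phase.
This proves a conjecture of \v{C}ern\'y, Teixeira and Windisch, which Cooper and Frieze
had settled for random regular graphs.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected graph on $n$ vertices, and let $\cW_v$ be a simple random
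walk on $G$ from a vertex $v$. The {\em vacant set} $\cR(t)$ consists of the vertices
not visited in steps $0,\ldots,t$. It induces a graph $\G(t)$, whose two largest
components we call $\cC_1(t)$ and $\cC_2(t)$. We ask how $\G(t)$ falls apart as $t$ grows.

Cooper and Frieze \cite{CF} answered this for a random $r$-regular graph, $r\ge3$. Put
\begin{equation}\label{tstar}
q=\frac{(r-2)^2}{r(r-1)},\qquad u^*=\frac{\log(r-1)}{q},\qquad t^*=u^*n .
\end{equation}
For $t\le(1-\e)t^*$ they found a giant component of explicit density, with all other
components of size $O(\log n)$. For $t\ge(1+\e)t^*$ only components of size $O(\log n)$
remain. Their proof rests on the fact that $\G(t)$ is uniformly distributed given its
degree sequence. Nothing of this kind holds on a fixed graph. Our aim is to show that
the transition is nevertheless a consequence of expansion alone.

We call $G$ a {\em $(\Delta,\gamma)$-expander} if its degrees are at most $\Delta$ and
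the second largest eigenvalue of the transition matrix of the walk is at most
$1-\gamma$. Bipartite graphs are allowed. The graph is always fixed, and $v$ is
arbitrary. An event holds {\em with high probability} (\whp) if it fails with
probability $o(1)$, and {\em with overwhelming probability} (\wop) if it fails with
probability $O(n^{-A})$ for every constant $A$. The letters $c,C$ denote positive
constants which may change from line to line. They depend only on $\Delta,\gamma$ and
any other parameters declared to be fixed. In proofs $n$ is assumed large.

\medskip\noindent{\bf Component structure on general expanders.}

\begin{theorem}\label{th1}
Fix $\Delta$ and $\gamma>0$. For every $(\Delta,\gamma)$-expander $G$ there is a
non-increasing function $\Theta_G:[0,\infty)\to[0,1]$, with
$|\Theta_G(u)-\Theta_G(u')|\le C|u-u'|^{c}$, such that with probability at least
$1-Cn^{-c}$ the following hold simultaneously for all $t\ge0$.
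\begin{enumerate}[(i)]
\item $\bigl||\cC_1(t)|-n\Theta_G(t/n)\bigr|\le Cn^{1-c}$.
\item For every $k\ge1$, at most $Cnk^{-c}$ vertices outside $\cC_1(t)$ lie in
components of $\G(t)$ of size at least $k$.
\item $|\cC_2(t)|\le Cn^{1-c}$.
\end{enumerate}
\end{theorem}

We next identify $\Theta_G$. Graphs $G_n$ {\em converge locally} to a random rooted
graph $(G_\infty,o)$ if, for each $R$, the ball of radius $R$ about a uniform vertex of
$G_n$ converges in law to the ball of radius $R$ about $o$. Let $\bar d$ be the limit of
the average degree. For a finite set $S$ in a transient graph, put
\[
\capa(S)=\sum_{z\in S}d(z)\Pr(\cW_z\text{ never returns to }S).
\]
The {\em vacant set of random interlacements} at level $u$ \cite{Sz,Te}, in our time
scale, is the random vertex set $\mathcal V^u$ whose law is determined by
\begin{equation}\label{RI}
\Pr(S\subseteq\mathcal V^u)=e^{-u\capa(S)/\bar d}\qquad\text{for all finite }S.
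\end{equation}
Let $\theta(u)$ be the probability, over $(G_\infty,o)$ and $\mathcal V^u$, that $o$
lies in an infinite component of $\mathcal V^u$.

\begin{theorem}\label{th2}
Let $G_n$ be $(\Delta,\gamma)$-expanders on $n\to\infty$ vertices which converge locally
to $(G_\infty,o)$. Then $G_\infty$ is transient, and
\[
\sup_{t\ge0}\left|\frac{|\cC_1(t)|}{n}-\theta(t/n)\right|\to0\qquad\text{in probability.}
\]
The function $\theta$ is H\"older continuous on $[0,\infty)$, and there is
$u_c\in(0,\infty)$ such that $\theta(u)>0$ if and only if $u<u_c$.
\end{theorem}

\noindent{\bf Component structure on locally tree-like expanders.}\\
Now let $G$ be $r$-regular, and suppose that for some constant $\alpha>0$,
\begin{equation}\label{tree}
\text{every ball of radius $\alpha\log n$ in $G$ contains at most one cycle.}
\end{equation}
The local limit is then the $r$-regular tree. There the vacant component of the root is
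a branching process \cite{Te}, and $\theta$ equals
\begin{equation}\label{thetar}
\theta_r(u)=e^{-u(r-2)/(r-1)}\bigl(1-(1-p+p\phi)^r\bigr),
\end{equation}
where $p=e^{-qu}$ and $\phi$ is the least root in $[0,1]$ of $\phi=(1-p+p\phi)^{r-1}$.
This is positive exactly when $u<u^*$.

\begin{theorem}\label{th3}
Fix $r\ge3$ and $\gamma,\alpha,\e,A>0$. There is a constant $K$ such that the following
hold for every $r$-regular $(r,\gamma)$-expander satisfying \eqref{tree}.
\begin{enumerate}[(i)]
\item With probability $1-O(n^{-A})$ we have $|\cC_2(t)|\le K\log n$ for all
$t\le(1-\e)t^*$.
\item We have \whp\ $|\cC_1(t)|=\theta_r(t/n)n+o(n)$, uniformly in $t\ge0$.
\end{enumerate}
\end{theorem}

Some comments on these statements are in order.
\begin{itemize}
\item Every sequence of graphs of bounded degree has a locally convergent subsequence.
So Theorem \ref{th2} describes all possible limits of $|\cC_1(t)|/n$ on expanders. No
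time is excluded, not even the critical one, and $\theta(u_c)=0$ is part of the conclusion.
\item The hypotheses of Theorem \ref{th3} are those of \cite{CTW}. As noted there, they
hold for the Lubotzky--Phillips--Sarnak graphs, and \whp\ for random regular graphs.
Part (i) is the conjecture stated after Theorem 1.3 of \cite{CTW}.
\item We do not obtain the critical exponent $2/3$ on fixed graphs, and we have not
optimised the exponent $c$ in Theorem \ref{th1}.
\end{itemize}

\subsection{Previous work}
Benjamini and Sznitman \cite{BS} began the subject on the torus, and proposed studying
it on expanders. For the present state of the torus problem see Duminil-Copin, Goswami,
Rodriguez, Severo and Teixeira \cite{DGRST}. The closest work to ours on fixed graphs is
by \v{C}ern\'y, Teixeira and Windisch \cite{CTW}. Under the hypotheses of Theorem
\ref{th3}, and for $t=un$ with $u$ fixed, they proved that $|\cC_1(t)|=O(\log n)$ if
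$u>u^*$, and that $|\cC_1(t)|=\Omega(n)$ and $|\cC_2(t)|=o(n)$ if $u<u^*$.

The later refinements of \cite{CF} use the randomness of the graph. They include the
critical window \cite{CT}, the critical scaling limit \cite{BhS}, and extensions to the
Erd\H{o}s--R\'enyi giant \cite{Wa} and the configuration model \cite{CH}. Dereich
\cite{De} found the local limit of the trace on general rapidly mixing graphs. He
related it to the giant along the lines of van der Hofstad's criterion \cite{vdH}, which
asks that two random vertices rarely lie in different large components. Theorem
\ref{th1}(ii) supplies this property on expanders.

For Bernoulli percolation on expanders, uniqueness and locality of the giant are proved
in \cite{ABS,BNP,AlBS}. The second component can there have polynomial size \cite{KLS},
but is logarithmic if small sets are sparse \cite{DK}. Goswami and Pal \cite{GP} treat
level sets of the metric graph free field on general expanders.

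We borrow several ideas. Deleting independent pieces of the walk is taken from
\cite{CTW}. Our pieces form the finitary interlacements of Bowen \cite{Bo}, and we
couple them to the walk by the soft local times of Popov and Teixeira \cite{PT}. Lemma
\ref{piv} is a Poisson form of the fluctuation bound of Aizenman, Kesten and Newman
\cite{AKN}; see also O'Donnell and Servedio \cite{OS}. We use it in the spirit of
Hutchcroft's two-ghost inequality \cite{Hu}. The plan of Lemmas
\ref{gap}--\ref{cloud2} follows Diskin and Krivelevich \cite{DK}.

The difficulty absent from Bernoulli percolation is that one piece of the walk might run
alongside a component and block all its exits. The main new step is Lemma \ref{heavy},
which shows that this is rare by exchanging the futures of two pieces where they meet.

\section{Clouds of short walks}
We replace the walk by many short independent walks, which can be added, removed and
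switched. It is convenient to make them lazy. Let $P$ be the transition matrix of the
walk that stays put with probability $1/2$, let $\pi$ be its stationary distribution,
and let $\rho=1-\gamma/2$. Then $1/\Delta\le n\pi(z)\le\Delta$, and by the spectral theorem
\begin{align}
\Bigl|\sum_{z\in S}\pi(z)P^j(z,S')-\pi(S)\pi(S')\Bigr|&\le\rho^j\sqrt{\pi(S)\pi(S')},\label{mix}\\
P^j(z,S)&\le\pi(S)+\rho^j\sqrt{\Delta|S|}.\label{mix1}
\end{align}
If $T\pi(S)=O(1)$, then by \eqref{mix1} the expected number of visits to $S$ in $T$
steps is $O(\log n)$, from any start. Iterating the Markov inequality $\log^2n$ times,
we see that
\begin{equation}\label{visits}
\text{if $T\pi(S)=O(1)$, then \wop\ a lazy walk of $T$ steps visits $S$ only $O(\log^3n)$ times.}
\end{equation}
We write $B_R(S)$ for the set of vertices within distance $R$ of $S$, and
$\partial S=B_1(S)\setminus S$.

\subsection{Definition and switching}
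Let $L$ be an integer with $\exp(\log^{1/3}n)\le L\le n^{1/20}$, and put $\kappa=1/L$.
Note that $\log n=L^{o(1)}$. A {\em killed walk} is a lazy walk which is stopped before
each step with probability $\kappa$. A {\em trajectory} is a possible outcome
$w=(w_0,\ldots,w_{|w|})$ of such a walk. Put
\[
\mu(w)=\kappa(1-\kappa)^{|w|}\pi(w_0)\prod_{i<|w|}P(w_i,w_{i+1}),\qquad \nu=2\kappa n\mu .
\]
Then $\mu$ is a probability measure, and
\begin{equation}\label{len}
\sum_w\nu(w)(|w|+1)=2n,\qquad \sum_w\nu(w)(|w|+1)^2\le4nL.
\end{equation}
A {\em cloud of level $u$} is a multiset $\om$ containing, independently for each $w$, a
Poisson number of copies of $w$ with mean $u\nu(w)$. These copies are its {\em members}.
A vertex is {\em vacant} if no member meets it, and the components induced by the vacant
vertices are {\em clusters}. We write $\cC_\om(x)$ for the cluster of $x$, which is
empty if $x$ is not vacant, and $\cC_1(\om)$ for a largest cluster. Let $Z_k(\om)$ count
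the vertices in clusters of size at least $k$. In any induced subgraph of $G$,
\begin{equation}\label{lip}
\text{deleting a vertex takes at most $\Delta k$ vertices out of the components of size $\ge k$.}
\end{equation}

We use two standard facts about Poisson processes \cite{LP}. For $F\ge0$, the Mecke
formula states that
\begin{equation}\label{mecke}
\E\sum_{w^1,\ldots,w^j\in\om}F(\om;w^1,\ldots,w^j)
=u^j\sum_{w^1,\ldots,w^j}\prod_i\nu(w^i)\;\E F\Bigl(\om+\sum_iw^i;w^1,\ldots,w^j\Bigr),
\end{equation}
where the first sum is over ordered tuples of distinct members. The Poincar\'e
inequality states that $\Var F\le u\sum_w\nu(w)\E(F(\om+w)-F(\om))^2$.

Reversibility gives a description of $\nu$ as seen from a vertex $z$. Let $X^-,X^+$ be
independent killed walks from $z$, and let $X^\pm$ be the reversal of $X^-$ followed by
$X^+$. Comparing weights term by term,
\begin{equation}\label{root}
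\sum_w\nu(w)\sum_{i:\,w_i=z}F(w,i)=2n\pi(z)\,\E F(X^\pm,|X^-|).
\end{equation}

A {\em visit} is a pair $(w,i)$ with $w\in\om$ and $0\le i\le|w|$. A {\em crossing} is
an ordered pair of visits $((w,i),(w',j))$, on distinct members, with $w_i=w'_j$. To
{\em switch} at this crossing is to replace $w,w'$ by
\[
\tilde w=(w_0,\ldots,w_i,w'_{j+1},\ldots,w'_{|w'|}),\qquad
\tilde w'=(w'_0,\ldots,w'_j,w_{i+1},\ldots,w_{|w|}).
\]
This turns a cloud $\om$ with a crossing $e$ into a cloud $\tilde\om$ with the crossing
$\tilde e=((\tilde w,i),(\tilde w',j))$. The clusters do not change.

\begin{lemma}\label{switch}
For $F\ge0$ we have $\E\sum_eF(\om,e)=\E\sum_eF(\tilde\om,\tilde e)$, where $e$ runs
over the crossings of $\om$.
\end{lemma}
\begin{proof}
Apply \eqref{mecke} with $j=2$ to each side. The map
$(w,i,w',j)\mapsto(\tilde w,i,\tilde w',j)$ is an involution. It preserves the two
starting points and the multiset of steps, so
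$\nu(\tilde w)\nu(\tilde w')=\nu(w)\nu(w')$.
\end{proof}

\subsection{Vacancy probabilities}
Let $\capa_L(S)$ be the $\nu$-measure of the trajectories meeting $S$. Thus $S$ is
vacant with probability $e^{-u\capa_L(S)}$. Applying \eqref{root} at the last visit to $S$,
\begin{equation}\label{cap}
\capa_L(S)=\sum_{z\in S}2n\pi(z)\Pr(\text{a killed walk from $z$ never returns to $S$})
\le2n\pi(S).
\end{equation}
Here a step that stays put counts as a return. Let $I_w(S)$ be the number of $i$ with
$w_i\in S$. For $|S|\le n^{1/2}$, \eqref{root} and \eqref{mix} give
\begin{equation}\label{second}
\sum_w\nu(w)I_w(S)^2\le4n\sum_{j\ge0}(1-\kappa)^j\bigl(\pi(S)^2+\rho^j\pi(S)\bigr)\le C|S|.
\end{equation}
Also $\sum_w\nu(w)I_w(S)=2n\pi(S)$, so $\capa_L(S)\ge c|S|$ by Cauchy--Schwarz. A vertex
lies in at most $(e\Delta)^k$ connected $k$-sets. Hence there is an integer
$U=U(\Delta,\gamma)$ such that
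\begin{equation}\label{peierls}
\Pr(|\cC_\om(x)|\ge k)\le e^{-k}\qquad\text{for $u\ge U$ and $k\le n^{1/2}$.}
\end{equation}

\begin{lemma}\label{local}
Let $(G_n,x_n)$ be rooted $(\Delta,\gamma)$-expanders, $n\to\infty$, with average degree
tending to $\bar d$. Suppose that for each $R$ the ball $B_R(x_n)$ is eventually
isomorphic to the ball $B_R(o)$ of a fixed rooted graph $(H,o)$. Then $H$ is transient.
For fixed $u$ and $k$, $\Pr(|\cC_\om(x_n)|\ge k)$ tends to the probability that $o$ lies
in a component of $\mathcal V^u$ of size at least $k$.
\end{lemma}
\begin{proof}
Fix a finite set $S$ in $H$, and identify it with its copy in $G_n$. Letting
$n\to\infty$ in \eqref{mix1} gives $P^j(z,S)\le\rho^j\sqrt{\Delta|S|}$ in $H$, so $H$ is
transient. By \eqref{mix1}, the probability in \eqref{cap} is within
$\kappa R+L\pi(S)+C\rho^R|S|^{1/2}$ of the probability that a lazy walk does not return
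to $S$ in $R$ steps. So it converges to the escape probability of the lazy walk on $H$,
which is half that of the simple walk. As $n\pi(z)\to d(z)/\bar d$, we get
$\capa_L(S)\to\capa(S)/\bar d$. By \eqref{RI} and inclusion--exclusion, the vacant set
in $B_k(x_n)$ converges in law to $\mathcal V^u\cap B_k(o)$.
\end{proof}

\section{Covering the walk by a cloud}
We show that the walk fits entirely inside a cloud of slightly greater total length. Put
\[
\ell=\lceil L^{9/10}\rceil,\qquad \d=L^{-1/20},\qquad \sigma=(1-\kappa)^{3\ell}=1-O(\d^2).
\]
Call $w$ {\em long} if $|w|\ge3\ell$. The long trajectories have $\mu$-measure $\sigma$.

Let $X=(X_i)_{i\ge0}$ be a stationary lazy walk. To each time $i$ attach two further
lazy walks of $\ell$ steps from $X_i$, called {\em tails}, all independent given $X$.
Independently of these, take independent variables $\lambda_k,a_k,b_k$ for $k\ge1$. Here
$\Pr(\lambda_k=3\ell+j)=\kappa(1-\kappa)^j$ for $j\ge0$, and $a_k,b_k$ are uniform on
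$\{0,\ldots,\ell-1\}$, except that $a_1=0$. Put $\tau_0=b_0=0$ and define the
{\em cut times}
\[
\tau_k=\tau_{k-1}+\lambda_k-a_k-b_k .
\]
By Chernoff bounds, \wop
\begin{equation}\label{tau}
\tau_k=kL+O(\d^2n)\qquad\text{for all }k=O(n/L).
\end{equation}
The trajectory $Y_k$, of length $\lambda_k$, has three parts. It begins with the first
$a_k$ steps of the first tail at $\tau_{k-1}$, reversed. It continues with
$X[\tau_{k-1},\tau_k]$, and ends with the first $b_k$ steps of the second tail at
$\tau_k$. Let $\cF_k$ be generated by $Y_j,a_j$ for $j\le k$ and $b_j$ for $j<k$. Note
that $\tau_k+b_k$ is $\cF_k$-measurable.

\begin{lemma}\label{couple}
Let $0\le t=O(n)$, and let $N$ be a bounded $(\cF_k)$-stopping time with
$|N-t/L|\le\d n/(2L)$ \wop. On an extended probability space there are a cloud $\om$ of
level $t/(2n)+\d$, a sub-multiset $\om^\circ\subseteq\om$, and a $\sigma$-field $\cG$
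containing $X$, the tails and all $\lambda_k,a_k,b_k$, with the following properties.
\begin{description}
\item[(a)] We have \wop\ $\om=Y_1+\cdots+Y_N+\om^\circ$.
\item[(b)] We have \wop\ $\max_z\Pr(\om^\circ\text{ meets }z\mid\cG)\le C\d$.
\item[(c)] Given $\om$, $\tau_N$ and $X_{\tau_N}$, the process
$(X_{\tau_N+i})_{i\ge0}$ is a lazy walk.
\end{description}
\end{lemma}
\begin{proof}
{\bf The law of $Y_k$.}
Call the last $\ell$ positions of $Y_k$ its {\em window}. Let $f_1=1$. For $k\ge2$, let
$f_k(z)\pi(z)$ be the fraction of the positions in the window of $Y_{k-1}$ that equal
$z$. Put
\[
g_k(w)=\frac{\one(w\text{ long})}{\sigma\ell}\sum_{i<\ell}f_k(w_i).
\]
We claim that
\begin{equation}\label{kernel}
\Pr(Y_k=w\mid\cF_{k-1})=g_k(w)\mu(w).
\end{equation}
For $k=1$ this is stationarity. Let $k\ge2$. The point at which $Y_{k-1}$ passes from
$X$ to a tail does not affect its law, so $b_{k-1}$ is independent of $\cF_{k-1}$. Hence
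$X_{\tau_{k-1}}$ has conditional law $f_k\pi$. Given also $X_{\tau_{k-1}}=z$ and
$a_k=i$, reversibility shows that $Y_k$ equals a given long $w$ with probability
$\sigma^{-1}\mu(w)\one(w_i=z)/\pi(z)$. Averaging over $z$ and $i$ gives \eqref{kernel}.

At least $\ell$ steps separate position $a_k$ of $Y_k$ from its window. So by \eqref{mix1},
\begin{equation}\label{window}
\text{given $\cF_{k-1}$, the law of the window of $Y_k$ is at most twice the stationary law.}
\end{equation}
With \eqref{kernel} this gives $\Pr(Y_k=w\mid\cF_{k-2})\le3\mu(w)$ for $k\ge2$.

{\bf The coupling.}
Give each trajectory $w$ an independent Poisson clock of rate $\mu(w)$. Let $\om$
contain a copy of $w$ for each ring of this clock up to reading $M=(t+2\d n)/L$. This is
a cloud of the required level.

We generate $Y_1,\ldots,Y_N$ from the same clocks. At stage $k$, run each clock $w$ at
speed $g_k(w)$ until one of them rings. Let $Y_k$ be the one that rings, and let $\xi_k$
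be the duration of the stage. Then sample $(b_{k-1},a_k)$ from its conditional law given
$\cF_{k-1}$ and $Y_k$, using fresh randomness. After stage $N$, sample all remaining
variables from their conditional law given $\cF_N$, and extend $(\xi_k)$ by independent
exponentials, again using fresh randomness. Let $\cG$ be generated by $X$, the tails and
all $\lambda_k,a_k,b_k,\xi_k$.

By \eqref{kernel} and lack of memory, the walk, the tails and the $\lambda_k,a_k,b_k$
have the correct joint law. The $\xi_k$ are independent exponentials of mean 1,
independent of these. After stage $k\le N$, clock $w$ reads
\[
\Phi_k(w)=\sum_{j\le k}\xi_jg_j(w),
\]
and we use this formula to define $\Phi_k$ for all $k$. Let $\om^\circ$ consist of the
rings with readings in $(\Phi_N(w),M]$. Given $\cG$, it is Poisson with means
$\mu(w)(M-\Phi_N(w))_+$. Part (c) holds by construction. Part (a) holds as soon as
$\Phi_k(Y_k)\le M$ for all $k\le N$.

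{\bf The readings.}
We may restrict to $k\le M=O(n/L)$. By \eqref{window}, the number of windows containing
a vertex $z$ is dominated by a binomial variable of mean $O(1)$, and so is \wop\ at most
$\log^2n$. By \eqref{visits}, \wop\ each window visits $z$ only $O(\log^3n)$ times. Also
$\xi_j\le\log^2n$ \wop. So \wop, for all $k\le M$, the function
$F_k=\sum_{j\le k}\xi_jf_j$ satisfies
\[
\max F_k\le L^{o(1)}n/\ell,\qquad \sum_z\pi(z)F_k(z)=\sum_{j\le k}\xi_j=k+O(\d^2n/L).
\]
For long $w$, $\sigma\Phi_k(w)$ is the average of $F_k$ over $w_0,\ldots,w_{\ell-1}$.
Hoeffding's inequality for reversible chains \cite{LeP} says that the average of
$F:V\to[0,b]$ over $\ell$ positions of a stationary lazy walk differs from its mean by
$x$ or more with probability at most
$2\exp\bigl(-2\frac{1-\rho}{1+\rho}\ell x^2/b^2\bigr)$. Call a long $w$
{\em $k$-atypical} if $|\Phi_k(w)-k|>\d n/(2L)$. Taking $x=\d n/(4L)$ gives
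$\ell x^2/b^2\ge L^{3/5-o(1)}$. Thus \wop
\begin{equation}\label{atyp}
\mu(w\text{ is $k$-atypical})\le e^{-\sqrt L}\qquad\text{for all }k\le M.
\end{equation}

The function $\Phi_{k-1}$ is determined by $\cF_{k-2}$ and the $\xi_j$. Given these, the
law of $Y_k$ is at most $3\mu$. So \wop\ $Y_k$ is not $(k-1)$-atypical.

It remains to bound the last term $\xi_kg_k(Y_k)$ of $\Phi_k(Y_k)$. This is trivial for
$k=1$. For $k\ge2$, condition on $\cF_{k-1}$, $b_{k-1}$ and $a_k$. The first $\ell$
positions of $Y_k$ then form two lazy walks. By \eqref{visits}, \wop\ they visit the
support of $f_k$ only $O(\log^3n)$ times. As $\max f_k\le L^{o(1)}n/\ell$ \wop, we get
$\xi_kg_k(Y_k)\le L^{o(1)}n/\ell^2=o(\d n/L)$. Therefore \wop\
$\Phi_k(Y_k)\le k+\d n/L\le M$ for all $k\le N$, which proves (a).

For (b), suppose that \eqref{atyp} and the bound on $N$ hold. Long trajectories that are
not $N$-atypical have $M-\Phi_N(w)\le3\d n/L$, and so contribute $O(\d)$ to the expected
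number of visits of $\om^\circ$ to $z$. Atypical trajectories contribute at most
$Me^{-\sqrt L}$ members in expectation. By \eqref{root}, trajectories that are not long
contribute $O(\ell/L)$ expected visits to $z$.
\end{proof}

\section{The evolution of $\G(t)$ on expanders}
In this section $L=\lfloor n^{1/20}\rfloor$. In Lemmas \ref{piv}--\ref{cloud1}, $\om$ is
a cloud of level $u\in(0,U+1]$, and the constants do not depend on $u$.

If two large clusters are close, deleting a few members joins them. We show that a
cluster has few members whose deletion enlarges it substantially, and that a member is
usually close to only a small part of any cluster. So large clusters are rarely close to
one another. On an expander this leaves room for only one.

\subsection{Pivotal members}
A member $w$ is {\em $m$-pivotal for $x$} if $|\cC_\om(x)|<m\le|\cC_{\om-w}(x)|$.

\begin{lemma}\label{piv}
The expected number of members that are $m$-pivotal for $x$ is at most $C\sqrt m$.
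\end{lemma}
\begin{proof}
Let $F(\om)=\one(|\cC_\om(x)|\ge m)$, and let $|\om|$ be the number of members. By
\eqref{mecke}, the expectation in question is
\[
u\sum_w\nu(w)\,\E\bigl(F(\om)-F(\om+w)\bigr)=-\E\bigl[F(\om)(|\om|-\E|\om|)\bigr].
\]
Explore $\cC_\om(x)$ by testing vertices $z_1=x,z_2,\ldots$, each adjacent to a vertex
already found vacant. Stop when the cluster is complete or $m$ vacant vertices have been
found. This takes at most $\Delta m+1$ tests and determines $F$. The $i$th test reveals
the members that meet $z_i$ but no earlier $z_j$. Given the past, their number $\eta_i$
is Poisson with some mean $\bar\eta_i\le2u\Delta$, by \eqref{cap}. At the end, the
members avoiding all tested vertices still have their original Poisson law. So the
conditional expectation of $|\om|-\E|\om|$ given the exploration is
$\sum_i(\eta_i-\bar\eta_i)$. This is a stopped martingale with second moment
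$\E\sum_i\bar\eta_i\le Cm$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Members that follow a cluster}
Fix integers $R,s\ge1$, and put $\Lambda=\Delta^{R+1}$, so that $|B_R(x)|\le\Lambda$. A
member $w$ and a cluster $D$ form a {\em heavy pair} if
\[
|D|<2s\qquad\text{and}\qquad|D\cap B_R(w)|\ge s^{1/4}.
\]
Let $\Psi_s$ be the sum of $|D\cap B_R(w)|$ over all heavy pairs.

\begin{lemma}\label{heavy}
$\E\Psi_s\le C\Lambda^3ns^{-1/10}$, where $C$ does not depend on $R$ or $s$.
\end{lemma}
\begin{proof}
Put $H=s^{1/4}$. By \eqref{len}, $\E\Psi_s\le\E\sum_{w\in\om}|B_R(w)|\le C\Lambda n$. So
we may assume that $s$ is large and that $\Lambda\le s^{1/20}$. If $s>n^{1/2}$ then
$L\le s^{1/10}$, and
\[
\E\Psi_s\le H^{-1}\E\sum_{w\in\om}|B_R(w)|^2\le C\Lambda^2nL/H\le C\Lambda^2ns^{-3/20}.
\]
So let $s\le n^{1/2}$. By \eqref{mix1} we can choose an integer $T=O(\log s)$, $T\ge1$,
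such that for every set $S$ with $|S|\le2s\Lambda$ and every starting vertex,
\begin{equation}\label{escape}
\Pr(\text{a killed walk is in $S$ at some time after $T$})\le1/4 .
\end{equation}

We single out two kinds of visit. A visit $(w,i)$ is {\em loaded} if there is a cluster
$D$ such that $|D|<2s$, $w_i\in B_R(D)$, and at least $H/2$ vertices of $D$ are within
distance $R$ of $\{w_i,\ldots,w_{|w|}\}$. A visit $(w,i)$ is {\em early} if there is a
cluster $D'$ such that $|D'\cap B_R(w)|\ge H/(8\Delta T)$, and the first time at which
$w$ is in $B_R(D')$ lies in $[i-T,i]$. Let $Q_{\rm load}$ and $Q_{\rm early}$ count
these visits.

Given a heavy pair, order the vertices of $D\cap B_R(w)$ by the time at which $w$ first
comes within distance $R$ of them. For each vertex in the first half of the order, this
time gives a loaded visit. A visit arises in this way from at most $\Lambda$ vertices. So
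\begin{equation}\label{load}
\Psi_s\le2\Lambda Q_{\rm load}.
\end{equation}
Clusters are disjoint, so for a given $w$ at most $8\Delta T|B_R(w)|/H$ of them can
serve as $D'$. Each makes at most $T+1$ visits early. So
\begin{equation}\label{early}
\E Q_{\rm early}\le CT^2\Lambda n/H.
\end{equation}

We now turn loaded visits into early ones by switching. Fix $\om$ and a loaded visit
$(w,i)$, with its cluster $D$. Let $X^-,X^+$ be independent killed walks from $w_i$. By
\eqref{escape}, with probability at least $1/2$ neither is in $B_R(D)$ after time $T$.
Suppose that this happens. As $w_i\notin D$, the two walks cover at most $2T$ vertices
of $D$, and the rest of $D$ falls into at most $2\Delta T$ clusters of $\om+X^\pm$.
Since $H/2-2T\ge H/4$, one of these clusters, $D'$, has at least $H/(8\Delta T)$
vertices within distance $R$ of $\{w_i,\ldots,w_{|w|}\}$.

At least one of $X^-,X^+$ meets $B_R(D')$. Indeed, if $D'=D$ then both start there, and
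otherwise $D'$ has a neighbour that one of them covers. The two walks are exchangeable.
So with probability at least $1/4$, neither is in $B_R(D)$ after time $T$, and there is
a cluster $D'$ as above such that $X^-$ meets $B_R(D')$.

In that case switch $\om+X^\pm$ at the crossing $((w,i),(X^\pm,j))$, where $j=|X^-|$.
The new member $\tilde w'$ is the reversal of $X^-$ followed by
$w_{i+1},\ldots,w_{|w|}$. It first enters $B_R(D')$ at a time in $[j-T,j]$. Hence the
visit $(\tilde w',j)$ is early.

By \eqref{mecke} and \eqref{root}, it follows that the expected number of crossings
whose second visit is early after switching is at least
$\frac{u}{2\Delta}\E Q_{\rm load}$. By Lemma \ref{switch}, this expected number equals
$\E Q$, where $Q$ counts the crossings whose second visit is early without switching.
Write $I_\om(z)=\sum_{w\in\om}I_w(\{z\})$. Then $\E I_\om(z)^2\le Cu$ by \eqref{second}.
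By Cauchy--Schwarz and \eqref{mecke},
\begin{align*}
(\E Q)^2&\le\E Q_{\rm early}\cdot\E\sum_{\text{visits }(w,j)}I_{\om-w}(w_j)^2\\
&=\E Q_{\rm early}\sum_z2un\pi(z)\,\E I_\om(z)^2\ \le\ Cu^2n\,\E Q_{\rm early}.
\end{align*}
Therefore $\E Q_{\rm load}\le C(n\E Q_{\rm early})^{1/2}$. With \eqref{load} and
\eqref{early} we get $\E\Psi_s\le C\Lambda^{3/2}ns^{-1/8}\log s$.
\end{proof}

\subsection{Large clusters}
\begin{lemma}\label{cloud1}
There is a constant $c_0\in(0,1/100]$ such that
$\E\bigl(Z_k(\om)-|\cC_1(\om)|\bigr)_+\le Cnk^{-c_0}$ for all $k\ge1$.
\end{lemma}
\begin{proof}
Let $R\ge1$. Let $W$ be the set of vertices $x$ for which some $y\in B_R(x)$ satisfies
\[
\cC_\om(y)\ne\cC_\om(x)\qquad\text{and}\qquad|\cC_\om(y)|\ge|\cC_\om(x)|\ge k .
\]
We first show that
\begin{equation}\label{W}
\E|W|\le Ce^{CR}nk^{-1/10}.
\end{equation}
For $s=2^jk$, let $\cP_s(x)$ be the event that $s\le|\cC_\om(x)|<2s$ and that some
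member meeting $B_R(x)$ is $2s$-pivotal for $x$. All vertices of a cluster $D$ have the
same $2s$-pivotal members. Let $m(D)$ be their number. Separating the heavy pairs from
the others, and using Lemmas \ref{piv} and \ref{heavy},
\begin{align*}
\sum_x\Pr(\cP_s(x))&\le s^{1/4}\,\E\sum_{D:\,s\le|D|<2s}m(D)+\E\Psi_s\\
&\le s^{1/4}\cdot\frac ns\cdot C\sqrt s+\E\Psi_s\ \le\ C\Lambda^3ns^{-1/10}.
\end{align*}

For each $y\in B_R(x)$ fix a shortest path $\Pi$ from $x$ to $y$. Suppose that
$s\le|\cC_\om(x)|<2s$ and that $y$ witnesses $x\in W$. Delete the members meeting $\Pi$
one at a time. At the end the cluster of $x$ has size at least $2s$, so $\cP_s(x)$ holds
at some stage. By \eqref{mecke}, the expected number of sets of members, all meeting
$\Pi$, whose deletion leaves a cloud in $\cP_s(x)$ is
\[
\sum_{i\ge0}\frac{(u\capa_L(\Pi))^i}{i!}\Pr(\cP_s(x))\le e^{CR}\Pr(\cP_s(x)).
\]
Summing over $y$, $x$ and $s$ gives \eqref{W}.

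Let $0<\e\le1$ and $R=\lceil C\log(2/\e)\rceil$. By \eqref{mix}, any two sets of at
least $\e n$ vertices are within distance $R$. Suppose that $Z_k-|\cC_1|\ge6\e n$. Then
the clusters of size at least $k$ can be divided into two families, each covering at
least $2\e n$ vertices. (If $|\cC_1|\ge2\e n$, let it form one family. Otherwise add
clusters to one family until it first covers $2\e n$ vertices.) If $|W|<\e n$, then each
family has $\e n$ vertices outside $W$, and two of these, one from each family, are
within distance $R$. But one vertex of any such pair is in $W$. So $|W|\ge\e n$, and
\[
\E(Z_k-|\cC_1|)_+\le6\e n+\E|W|/\e\le6\e n+C\e^{-C}nk^{-1/10}.
\]
Take $\e=k^{-c_0}$ with $c_0$ small.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $z_k(u)=\E Z_k(\om)/n$ for a cloud of level $u$. Put $k_*=\lceil n^{1/10}\rceil$ and
$\Theta=\Theta_G=z_{k_*}$. As $|\cC_1|\le Z_{k_*}+k_*$, Lemma \ref{cloud1} and
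\eqref{peierls} give
\begin{equation}\label{zk}
0\le z_k(u)-\Theta(u)\le Ck^{-c_0}\qquad\text{for all $u\ge0$ and $k\le k_*$.}
\end{equation}
By \eqref{len} and \eqref{lip}, $|z_k(u)-z_k(u')|\le2\Delta k|u-u'|$. For
$0<|u-u'|\le1$, take $k=\min\{k_*,\lceil|u-u'|^{-1/2}\rceil\}$, and use \eqref{zk} if
$k<k_*$. This gives
\begin{equation}\label{holder}
|\Theta(u)-\Theta(u')|\le C|u-u'|^{c_0/2}.
\end{equation}

Let $u\le U+1$ and $\beta=c_0/40$. By the Poincar\'e inequality, \eqref{len} and
\eqref{lip}, we have $\Var Z_k\le Ck^2nL\le Cn^{5/4}$ for $k\le k_*$. So with
probability $1-O(n^{-2/5})$, $|Z_k-nz_k|\le n^{9/10}$ for all $k\le k_*$. Now apply the
Markov inequality to Lemma \ref{cloud1} with $k=k_*$. With probability $1-O(n^{-2\beta})$,
\begin{equation}\label{cloudest}
|\cC_1(\om)|\ge n\Theta(u)-Cn^{1-2\beta},\qquad
Z_k(\om)\le n\Theta(u)+Cnk^{-c_0}\quad(k\le k_*).
\end{equation}

We transfer this to $\cW_v$. Fix $t\le Un$, and put $h=\lceil n^{1-\beta}\rceil\ge\d n$
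and $t'=2t+2h$. Apply Lemma \ref{couple} at time $t'$, with
$N=\lfloor(t'+\d n/3)/L\rfloor$. The cloud has level $u=t/n+h/n+\d$. By \eqref{tau},
\wop\ $\tau_N\ge t'$, so the steps $0,\ldots,t'$ of $X$ correspond to distinct visits of
$\om$. By \eqref{len} and the Chebyshev inequality, $\om$ has at most $t'+3h$ visits in
all, with probability $1-O(n^{-1/2})$.

The expected number of visits of $X[0,h]$ to $v$ is $(h+1)\pi(v)$. Given that there is a
visit, it is $O(1)$, by \eqref{mix1}. So $X$ hits $v$ by time $h$ with probability at
least $cn^{-\beta}$. Condition on this event. All failure probabilities above are still
$O(n^{-\beta})$. Starting $X$ at its first visit to $v$, and erasing the steps that stay
put, we obtain a copy of $\cW_v$. Its first $t$ steps \wop\ take between $2t-h$ and
$2t+h$ steps of $X$. Then $\cR(t)$ contains the vacant set of $\om$, and has at most
$6h$ further vertices.

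Let $Z_k(t)$ count the vertices in components of $\G(t)$ of size at least $k$. By
\eqref{lip}, \eqref{holder} and \eqref{cloudest}, with probability $1-O(n^{-\beta})$,
\begin{equation}\label{walkest}
|\cC_1(t)|\ge n\Theta(t/n)-Cn^{1-c},\qquad Z_k(t)\le n\Theta(t/n)+Cnk^{-c}
\end{equation}
for all $k\le n^{\beta/2}$. Since $Z_k(t)$ is non-increasing in $k$, this extends to all
$k\le n$ on reducing $c$.

Take a union bound over about $n^{\beta/2}$ evenly spaced times from $0$ to $Un$. Both
$|\cC_1(t)|$ and $Z_k(t)$ are non-increasing in $t$. So by \eqref{holder}, after
reducing $c$ again, \eqref{walkest} holds for all $t\le Un$ with probability
$1-O(n^{-\beta/2})$. It then holds for $t>Un$ too, as $\Theta(U)\le e^{-k_*}$.

Part (i) follows from \eqref{walkest} and the bound $|\cC_1(t)|\le Z_k(t)+k$ with
$k=\lceil n^{1/2}\rceil$. The number of vertices in (ii) is $(Z_k(t)-|\cC_1(t)|)_+$, so
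(ii) follows as well. Taking $k=|\cC_2(t)|$ in (ii) gives $k^{1+c}\le Cn$, and hence
(iii). \qed

\subsection{Proof of Theorem \ref{th2}}
Let $\theta_k(u)$ be the probability that $o$ lies in a component of $\mathcal V^u$ of
size at least $k$. Couple the uniform roots of the $G_n$ so that the local convergence
is almost sure. Lemma \ref{local} then shows that $G_\infty$ is transient and that
$z_k(u)\to\theta_k(u)$. As $\theta_k\downarrow\theta$, \eqref{zk} gives
$\Theta_{G_n}(u)\to\theta(u)$. By \eqref{holder} and \eqref{peierls}, the convergence is
uniform, $\theta$ is H\"older continuous, and $\theta(U)=0$. The first assertion now
follows from Theorem \ref{th1}(i).

Finally $\theta(0)=1$, because $G_\infty$ is infinite and connected. Since $\theta$ is
continuous and non-increasing, the set where it is positive is an interval $[0,u_c)$
with $0<u_c\le U$. \qed

\section{The evolution of $\G(t)$ on locally tree-like expanders}
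From now on $G$ is as in Theorem \ref{th3}, $0<\e<1$, and
\[
L=\lceil\exp(\log^{1/3}n)\rceil,\qquad R_1=\lceil\log^{1/2}n\rceil,\qquad u_1=(1-\e/4)u^*.
\]
Note that $n\pi(z)=1$. We record three consequences of \eqref{tree}.

First, in a graph with at most one cycle, at most two non-backtracking walks of a given
length join two given vertices. So $|B_{R_1}(x)|\ge2^{R_1-1}$.

Second, let $R$ be constant. All vertices $y\in B_{R_1}(x)$ for which $B_R(y)$ is not a
tree see the same cycle, so there are at most $r^{R+1}$ of them. By double counting, $G$
has only $o(n)$ such vertices. Thus the graphs converge locally to the $r$-regular tree,
and Theorem \ref{th3}(ii) follows from Theorem \ref{th2} and \eqref{thetar}.

Third, for each $\zeta>0$ there is $c>0$ such that
\begin{equation}\label{sparse}
\text{every set of $m\le n^c$ vertices spans at most $(1+\zeta)m$ edges.}
\end{equation}
Indeed, a minimal set with more edges induces a graph of minimum degree at least 2, with
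no path of $b=\lceil1/\zeta\rceil$ vertices of degree 2. From any vertex this graph has
at least $2^j$ non-backtracking walks of length $bj$. Taking
$j=\lfloor b^{-1}\alpha\log n\rfloor$ gives $2^j\le2m$.

\subsection{Clusters of intermediate size}
\begin{lemma}\label{gap}
There are constants $c_1,m_0>0$ such that for $0<u\le u_1$, $x\in V$ and
$m_0\le m\le n^{c_1}$, we have $\Pr(|\cC_\om(x)|=m)\le e^{-c_1m}$.
\end{lemma}
\begin{proof}
The $r$-regular tree has $\frac{r}{(r-2)m+2}\binom{(r-1)m}{m-1}$ subtrees of size $m$
containing the root \cite{BFM}. Lifting spanning trees, we see that $x$ lies in at most
$\chi^m$ connected $m$-sets, where $\chi=(r-1)^{r-1}/(r-2)^{r-2}$. On $[0,1]$ the
function $\chi p(1-p)^{r-2}$ is less than 1 except at $p=1/(r-1)=e^{-qu^*}$. Choose
$u_0\in(0,u_1)$ with $\chi(1-e^{-qu_0})^{r-2}\le1/2$, and put $\bar u=\max\{u,u_0\}$.
Then $\chi e^{-qu}(1-e^{-q\bar u})^{r-2}\le1-c$ for all $u\le u_1$. So it suffices to
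show, for small fixed $\eta>0$ and each connected $m$-set $S$, that
\begin{equation}\label{goal}
\Pr(S\text{ is a cluster})\le\bigl(e^{-qu}(1-e^{-q\bar u})^{r-2}\bigr)^me^{O(\eta)m},
\end{equation}
where the implied constant does not depend on $\eta$.

Take $R=R(\eta)$ large. Call $y\in\partial S$ {\em free} if both of the following hold.
\begin{enumerate}[(1)]
\item The ball of radius $R$ about $y$ in $G-S$ is a tree, joined to $S$ by exactly one edge.
\item A killed walk from $y$ is in $B_1(S)$ at some time after $R$ with probability at
most $\eta$.
\end{enumerate}
Let $F$ be the set of free vertices. We claim that $|F|\ge(r-2-\eta)m$. By \eqref{mix},
the probabilities in (2) sum to at most $Cm(\rho^R+Lm/n)$, so at most $\eta m/2$
vertices fail (2).

For (1), extend a spanning tree of $S$ to a spanning tree of $B_{R+1}(S)$. By
\eqref{sparse}, $B_{R+1}(S)$ spans at most $\zeta r^{R+2}m+1$ further edges. If $y$
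fails (1), it is within distance $R$ of one of these edges. So at most
$2r^{R+1}(\zeta r^{R+2}m+1)$ vertices fail (1). At least $(r-2-2\zeta)m$ edges leave
$S$. A vertex satisfying (1) receives one of them, and any other vertex receives at most
$r$. The claim follows on choosing $\zeta$ small, and then $c_1$ small and $m_0$ large.

For its first $R$ steps, or until it hits $S$, a walk from a free vertex $y$ moves as on
the $r$-regular tree. On the tree, a given neighbour of the start is never hit with
probability $\frac{r-2}{r-1}$. Hence a killed walk from $y$
\begin{itemize}
\item avoids $S$ with probability $\frac{r-2}{r-1}+O(\eta)$;
\item avoids $S$ and never returns to $y$ with probability $\frac{r-2}{2r}+O(\eta)$;
\item reaches another free vertex before hitting $S$ with probability at most $\eta$.
\end{itemize}
By \eqref{cap}, considering only first steps into $F$,
\begin{equation}\label{Svac}
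\capa_L(S)\ge2|F|\cdot\frac{1-\kappa}{2r}\Bigl(\frac{r-2}{r-1}-O(\eta)\Bigr)\ge(q-O(\eta))m.
\end{equation}

The members that avoid $S$ are independent of the event that $S$ is vacant, and if $S$
is a cluster they cover $F$. By \eqref{root} at the first visit to $y\in F$, the
trajectories that meet $y$ and avoid $S$ have $\nu$-measure
$2\cdot\frac{r-2}{2r}\cdot\frac{r-2}{r-1}+O(\eta)=q+O(\eta)$. So the members that avoid
$S$ and meet exactly one free vertex cover the free vertices independently, each with
probability at most $\psi=1-e^{-\bar u(q+C\eta)}$. Here $\psi\ge c$.

By \eqref{root} at the first visit to $F$, and the strong Markov property, the
trajectories that avoid $S$ and meet exactly $j\ge2$ free vertices have measure at most
$2|F|\eta^{j-1}$. Let $J$ be the sum of $j$ over all such members. The probability that
the members avoiding $S$ cover $F$ is at most
\[
\E\psi^{|F|-J}\le\psi^{|F|}\exp\Bigl(2u|F|\sum_{j\ge2}\eta^{j-1}\psi^{-j}\Bigr)
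\le(1-e^{-q\bar u})^{(r-2)m}e^{O(\eta)m}.
\]
Together with \eqref{Svac}, this proves \eqref{goal}.
\end{proof}

\subsection{Merging the large clusters}
Let $k=\lceil K\log n\rceil$, where $K$ is a constant. A cluster is {\em large} if it
has at least $k$ vertices.

\begin{lemma}\label{dense}
For $0<u\le u_1$, \wop\ every vertex is within distance $R_1$ of a large cluster.
\end{lemma}
\begin{proof}
Let $\theta=\theta_r(u_1)>0$. Choose $m_1\ge m_0$ with
$\sum_{m\ge m_1}e^{-c_1m}\le\theta/4$. By Lemma \ref{local} and monotonicity in $u$,
there is a constant $R$ such that $\Pr(|\cC_\om(y)|\ge m_1)\ge3\theta/4$ whenever
$B_R(y)$ is a tree. By Lemma \ref{gap}, such a $y$ lies in a large cluster with
probability at least $\theta/2$. Fix $x$ and put $B=B_{R_1}(x)$. Then a uniform vertex
of $B$ lies in a large cluster with probability at least $\theta/3$.

Perform $\lceil\log^2n\rceil$ trials on the same cloud. In each, choose $y\in B$
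uniformly and explore as in Lemma \ref{piv} to decide whether its cluster is large. Let
$S$ be the set covered by the members revealed in earlier trials. Given those trials,
the unrevealed members are dominated by a fresh cloud of level $u$. So by \eqref{lip},
the trial succeeds with conditional probability at least $\theta/3-rk|S|/|B|$.

In all, $O(\log^3n)$ vertices are tested. Moreover, \wop\ each vertex meets at most
$\log^2n$ members, and each member has at most $L\log^2n$ vertices. In that case
$|S|\le L^{1+o(1)}=o(|B|/k)$ throughout. The probability that this bound on $|S|$ holds
and all trials fail is at most $(1-\theta/4)^{\log^2n}$.
\end{proof}

Let $\cB$ be the set of clouds with at least two large clusters.

\begin{lemma}\label{cloud2}
For every $A'>0$ there is $K$ such that $\Pr(\om\in\cB)=O(n^{-A'})$, uniformly in
$0<u\le(1-\e/3)u^*$.
\end{lemma}
\begin{proof}
Take $K=(A'+2)/c_1$ and $\e'=\min\{1/(8K),\e u^*/12\}$. Form $\om'$ by adding to $\om$
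an independent cloud of level $\e'$. Its level is at most $u_1$. With probability
$1-O(n^{-A'-1})$, the cloud $\om'$ has the following properties.
\begin{enumerate}[(1)]
\item Every large cluster has at least $n^{c_1}$ vertices.
\item Every vertex is within distance $R_1$ of a large cluster.
\item Every member has at most $L\log^2n$ vertices.
\item Every path with at most $2R_1+1$ edges meets at most $J=C\log n/\log\log n$ members.
\end{enumerate}
Here (1) and (2) come from Lemmas \ref{gap} and \ref{dense}. For (4), there are
$n^{1+o(1)}$ such paths. The number of members meeting one of them is Poisson with mean
$O(R_1)$, and so exceeds $J$ with probability at most $(O(R_1)/J)^J=n^{-C/2+o(1)}$.

Fix such an $\om'$. We recover $\om$ by deleting each member independently with
probability $\e'/(u+\e')\ge c$. Divide the large clusters of $\om'$ into two non-empty
families, with unions $S_1,S_2$ where $|S_1|\le|S_2|$. Assign each vertex of $G$ to a
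nearest large cluster. This splits $V$ into two parts, and by the spectral gap at least
$c|S_1|$ edges run between them. By (2), each of these edges extends, by at most $R_1$
edges at each end, to a path from $S_1$ to $S_2$.

A vertex lies on at most $r^{R_1+2}$ of these paths. So by (3) and (4), each path shares
a member with only $n^{o(1)}$ others, and we can select $|S_1|n^{-o(1)}$ paths no two of
which meet a common member. These are vacant in $\om$ independently, each with
probability at least $c^J=n^{-o(1)}$. Thus $S_1$ and $S_2$ fail to be joined in $\om$
with probability at most $\exp(-|S_1|n^{-o(1)})$. If $S_1$ consists of $j$ clusters then
$|S_1|\ge jn^{c_1}$, and there are at most $n^j$ choices for it. So \wop\ no division
fails. Altogether, with probability $1-O(n^{-A'-1})$, all large clusters of $\om'$ lie
in one cluster of $\om$.

On the other hand, suppose that $\om\in\cB$, and choose connected $k$-sets in two
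different clusters of $\om$. By \eqref{cap}, both stay vacant in $\om'$ with conditional
probability at least $e^{-4k\e'}\ge1/n$. If they do, then $\om'$ has large clusters in
different clusters of $\om$. Hence $\Pr(\om\in\cB)/n=O(n^{-A'-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}
Only part (i) remains. Take $K$ from Lemma \ref{cloud2} with $A'=2A+8$. Let $X$ be the
stationary lazy walk, and let $\cB_t$ be the event that $G-X[0,t]$ has two components of
size at least $k$. We show that
\begin{equation}\label{Bt}
\Pr(\cB_t)=O(n^{-A-2})\qquad\text{for each }t\le2(1-\e/2)t^*.
\end{equation}
This suffices. Summing over $t$ and conditioning on $X_0=v$ each cost a factor $O(n)$,
and \wop\ the lazy walk makes at least $(1-\e)t^*$ proper moves in $2(1-\e/2)t^*$ steps.

Let $N$ be the least $j\ge0$ with $\tau_j+b_j\ge t-L$. This is a bounded stopping time,
and by \eqref{tau} Lemma \ref{couple} applies. The level of $\om$ is at most
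$(1-\e/3)u^*$. We always have $t-\tau_N\le2L$. If $N\ge1$, then by lack of memory the
overshoot $\tau_N+b_N-(t-L)$ is stochastically at most $\lambda_1$. So in all cases
$\Pr(\tau_N\le t)\ge1-e^{-1}-o(1)$, and this event is independent of $X$.

Fix a walk $X[0,t]$ in $\cB_t$. By \eqref{visits}, we may assume that it visits each
vertex $O(\log^3n)$ times. Let $S$ be the union of two connected $k$-sets in different
components of $G-X[0,t]$. The geometric parts of the $\lambda_j$ can be generated by
tossing a coin of bias $\kappa$ at each time. So each $i\ge1$ is a cut time with
probability at most $\kappa$. The expected number of tails at cut times in $[1,t]$ that
meet $S$ is therefore at most
\[
2\kappa\cdot O(\log^3n)\sum_{z\in V}\sum_{j\le\ell}P^j(z,S)=O(\kappa\ell k\log^3n)=o(1).
\]
Thus with conditional probability at least $1/2$, we have $\tau_N\le t$ and
$Y_1,\ldots,Y_N$ all avoid $S$. When the bound of Lemma \ref{couple}(b) holds,
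$\om^\circ$ avoids $S$ with probability at least $1-2Ck\d\ge1/2$, given $\cG$.

Suppose that all of this happens, and that Lemma \ref{couple}(a) holds. Put
$Y^*=X[\tau_N,t]$. Then $\om+Y^*$ covers $X[0,t]$ and avoids $S$, so it lies in $\cB$. Hence
\[
\Pr(\cB_t)\le4\Pr(\tau_N\le t,\ \om+Y^*\in\cB)+O(n^{-A-2}).
\]
By Lemma \ref{couple}(c), and because $|Y^*|\le2L$, we have
$\Pr(\tau_N\le t,\,Y^*=w\mid\om)\le CnL\mu(w)$. Also $\E|\om|\ge1$, so
$\E|\om|^2\le2(\E|\om|)^2$. By \eqref{mecke} and Cauchy--Schwarz,
\begin{align*}
\Pr(\tau_N\le t,\ \om+Y^*\in\cB)&\le CnL\sum_w\mu(w)\Pr(\om+w\in\cB)\\
&=CnL\,\frac{\E\bigl[|\om|\one(\om\in\cB)\bigr]}{\E|\om|}\ \le\ Cn^2\,\Pr(\om\in\cB)^{1/2}.
\end{align*}
By Lemma \ref{cloud2} this is $O(n^{-A-2})$, which proves \eqref{Bt}. \qed

\end{document}
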